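\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fP}{\mathfrak{P}}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\ld}{ld}
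\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\stabirr}{stab.irr}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title[Stable rationality and degree of irrationality]
{Stably rational varieties of large degree of irrationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the degree of irrationality is unbounded on every stable
birational class of complex varieties. In particular, there are stably
rational varieties of dimension $n$ whose degree of irrationality is at
least $(1/2-o(1))n$. This gives a negative answer to the quantitative form
of Zariski's birational cancellation problem. Our examples are families of
torsors under algebraic tori whose character lattices are stably free
modules over a definite quaternion order.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sect.intro}

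Let $X$ be an irreducible complex variety of dimension $n$. Its
\emph{degree of irrationality} $\irr(X)$ is the smallest degree of a dominant
rational map $X \dashrightarrow \bbP^n$; see \cite{hm}, \cite{bdelu} and the
survey \cite{cm}. Its \emph{stable degree of irrationality}, introduced by
F.~Bastianelli \cite{bastianelli}, is
\[ \stabirr(X) = \min_{m \geq 0} \, \irr(X \times \bbP^m) \, . \]
Zariski's birational cancellation problem asked whether a stably rational
variety is rational, that is, whether $\stabirr(X) = 1$ implies $\irr(X) = 1$.
A.~Beauville, J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc and P.~Swinnerton-Dyer
\cite{bcss} showed that it does not, and further counterexamples were recently
found by Yu.~Tschinkel and Zh.~Zhang \cite{tz}. The former are conic bundles
over a rational surface and the latter are cubic threefolds, so all of them
have $\irr(X) = 2$.

This leaves the quantitative form of the problem, which to our knowledge has
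remained open. Is $\irr(X)$ bounded by a function of $\stabirr(X)$? In
particular, is it bounded on stably rational varieties? In this paper we show
that the answer to both questions is ``no''. Our main result is the following.

\begin{thm} \label{thm.main}
Let $Z$ be an irreducible complex variety (possibly a point) and let
$p > 10^{14}$ be a prime congruent to $3$ modulo $4$. Then there exists an
irreducible complex variety $X$ of dimension $\dim(Z) + 2p + 1$ such that

\smallskip
(a) $X$ is stably birational to $Z$, and

\smallskip
(b) for any variety $Y$, every dominant generically finite rational map
$X \dashrightarrow Y \times \bbP^1$ has degree $\geq p$.

\smallskip
\noindent
In particular, $\irr(X) \geq p$, while $\stabirr(X) = \stabirr(Z)$.
\end{thm}

Thus no stable birational invariant bounds the degree of irrationality from
above. Taking $Z$ to be a projective space, and using the prime number theorem
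for arithmetic progressions, we obtain:

\begin{cor} \label{cor.main}
As $n \to \infty$, there exist stably rational complex varieties $X$ of
dimension $n$ with $\irr(X) \geq (1/2 - o(1)) \, n$.
\end{cor}

\subsection*{Earlier lower bounds}
The first rationally connected varieties of arbitrarily large degree of
irrationality were found by N.~Chen and D.~Stapleton \cite{cs}; see also the
recent work of E.~Fiammengo \cite{fiammengo}. Like Theorem~\ref{thm.main},
these results bound the degree of maps to ruled varieties. They rely on
differential forms on a degeneration to positive characteristic, and the same
forms obstruct stable rationality \cite{totaro}. For very general
hypersurfaces of large degree, $\irr$ and $\stabirr$ are equal, by a theorem
of R.~Yang \cite{yang}.

To prove Theorem~\ref{thm.main} we need an obstruction that disappears on
multiplication by a projective space. Birational rigidity, in the sense of
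V.~A.~Iskovskikh and Yu.~I.~Manin \cite{im}, is of this kind. It can rule out
maps of degree $2$, since these come from birational involutions. However, as
is pointed out in the introduction to \cite{cm}, maps of higher degree need
not be Galois, and the group of birational automorphisms says little about
them. We get around this by combining rigidity with a congruence for degrees.

\subsection*{Outline of the proof}
Our variety $X$ is fibered over a base $B$, and the generic fiber $E$ is a
torsor under a stably rational torus. Suppose
$X \dashrightarrow Y \times \bbP^1$ has degree $< p$, and let $C$ be the
generic fiber of $X \dashrightarrow Y$.

After an extension of degree $4$, the torsor $E$ becomes birational to a
product of two Severi--Brauer varieties. A degree formula then shows that the
function field of $E$ has no proper subfields of index $< p$ containing
$\bbC(B)$; see Section~\ref{sect.torsors}. Consequently, $C$ maps birationally
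onto its image in $\bbP^1 \times B$, and this bounds the genus of $C$ from
above.

The character lattice of our torus is chosen in Section~\ref{sect.lattice} so
that its Galois-invariant polytopes are wide. This yields an inequality of
Noether--Fano type, which bounds the genus of $C$ from below in terms of the
divisor along which the torus degenerates; see Sections~\ref{sect.newton}
and~\ref{sect.genus}. Finally, in Section~\ref{sect.proof} we show that this
divisor can be made as large as we like without changing the stable birational
type of $E$. The two bounds then contradict each other. The idea of letting a
family degenerate often, while controlling the stable birational type of its
generic fiber, goes back to \cite{bcss}.

\section{Stably free modules over a quaternion order}
\label{sect.lattice}

Throughout the paper $p$ is a prime congruent to $3$ modulo $4$,
$\zeta \in \bbC$ is a primitive $p$th root of unity, and
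\[ \Gamma = \langle \sigma, \tau \mid \sigma^p = \tau^4 = 1, \;
\tau \sigma \tau^{-1} = \sigma^{-1} \rangle \]
is the binary dihedral group of order $4p$. Let
\[ \Lambda = \bbZ\Gamma / (1 + \sigma + \dots + \sigma^{p-1}, \, 1 + \tau^2)
= \bbZ[\zeta] \oplus \bbZ[\zeta] j \, , \]
where $j^2 = -1$ and $jz = \overline{z} j$ for $z \in \bbZ[\zeta]$. This is an
order in a totally definite quaternion algebra over
$F = \bbQ(\zeta + \zeta^{-1})$. The field $F$ has degree $n = (p-1)/2$ and
discriminant $p^{n-1}$; we denote its ring of integers by $R$.

If $\fq$ is a prime of $R$ not dividing $p$, then $\fq$ is unramified in
$\bbZ[\zeta]$. Hence the completion $\Lambda_{\fq}$ is an Azumaya algebra, and
$\Lambda_{\fq} \simeq \mathrm{M}_2(R_{\fq})$. Let $\fp$ be the prime of $R$
over $p$, and put $\fP = (1 - \zeta)\Lambda = \Lambda(1 - \zeta)$. Since
$\Lambda/\fP = \bbF_p[j] = \bbF_{p^2}$ is a field, $\Lambda_{\fp}$ is the
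valuation ring of a division algebra. Thus $\Lambda$ is a maximal order of
reduced discriminant $\fp$.

All modules will be finitely generated left modules. A $\Lambda$-module $M$ is
\emph{stably free of rank one} if $M \oplus \Lambda^i \simeq \Lambda^{i+1}$
for some $i \geq 0$. Such a module is a $\Gamma$-lattice of rank $2p-2$, on
which $\tau^2$ acts as $-1$ and $\sigma$ has no non-zero fixed vectors.

\subsection*{Stable rationality}

Let $I \subset \bbZ\Gamma$ be the set of elements annihilated by both
$1 + \sigma + \dots + \sigma^{p-1}$ and $1 + \tau^2$. The module $I$ is
induced from the subgroup
$\Gamma_0 = \langle \sigma \rangle \times \langle \tau^2 \rangle$, namely from
the tensor product of the augmentation ideals of the two factors. Hence $I$ is
generated by $(1 - \sigma)(1 - \tau^2)$, and $I \simeq \Lambda$.

\begin{lem} \label{lem.stably-rational}
Let $M$ be a stably free $\Lambda$-module of rank one and let $L/K$ be a
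Galois extension with group $\Gamma$. Then the $K$-torus split by $L$, with
character lattice $M$, is stably rational over $K$.
\end{lem}

\begin{proof}
The image of the natural map
$\bbZ\Gamma_0 \to \bbZ\langle \sigma \rangle \oplus \bbZ\langle \tau^2 \rangle$
consists of the pairs with equal augmentations. The invariant element
$(1 + \sigma + \dots + \sigma^{p-1}, \, n(1 + \tau^2))$ has augmentations $p$
and $p - 1$, so it spans a complement to this image. Inducing to $\Gamma$, we
obtain an exact sequence
\[ 0 \longrightarrow I \longrightarrow
\bbZ\Gamma \oplus \bbZ[\Gamma/\Gamma_0] \longrightarrow
\bbZ[\Gamma/\langle \tau^2 \rangle] \oplus \bbZ[\Gamma/\langle \sigma \rangle]
\longrightarrow 0 \, . \]
Thus the torus with character lattice $I \simeq \Lambda$ is the quotient of a
quasi-trivial torus by a quasi-trivial subtorus. By Hilbert's Theorem~90 it is
stably rational. The lemma now follows from the isomorphism
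$M \oplus \Lambda^i \simeq \Lambda^{i+1}$.
\end{proof}

\subsection*{Wide lattices}

\begin{defn} \label{def.wide}
We will call a $\Gamma$-lattice $M$ \emph{wide} if
\[ \max_{\gamma \in \Gamma} \, u(\gamma m) \geq 4 \]
for every non-zero $m \in M$ and every non-zero $u \in \Hom(M, \bbZ)$.
\end{defn}

The free module $\Lambda$ is not wide. The existence of stably free modules
that are not free, over orders of this kind, was discovered by R.~G.~Swan
\cite{swan}. The method of counting them by the mass formula is due to
M.-F.~Vign\'eras \cite{vigneras}. We shall show that there are too many of
them for all to fail Definition~\ref{def.wide}.

\begin{lem} \label{lem.submodules}
A finite cyclic $\Lambda$-module $Q$ has at most $|Q|^{1/2}$ submodules.
\end{lem}

\begin{proof}
We may assume that $Q$ is supported at a single prime of $R$. If this prime is
$\fp$, then $Q = \Lambda/\fP^a$ has $p^{2a}$ elements and $a + 1 \leq p^a$
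submodules.

Now suppose $Q$ is supported at $\fq \neq \fp$, and let $q = |R/\fq|$. Then
$q \equiv \pm 1 \pmod p$, so $q \geq 4$ if $p \geq 7$, which is the only case
we shall need and which we assume from now on. Under Morita equivalence $Q$
corresponds to an $R$-module $R/\fq^a \oplus R/\fq^b$, with $a \leq b$ and
$|Q| = q^{2(a+b)}$. A submodule of this direct sum is determined by its
intersection with the first summand, its projection to the second summand, and
a homomorphism from this (cyclic) projection to a quotient of the first
summand. Hence the number of submodules is at most
$(a+1)(b+1)q^a \leq 4^b q^a \leq q^{a+b}$.
\end{proof}

\begin{prop} \label{prop.wide}
If $p > 10^{14}$, then there exists a wide stably free $\Lambda$-module of
rank one.
\end{prop}

\begin{proof}
Let $h$ and $h^+ \leq 2^n h$ be the class number and the narrow class number
of $F$. The mass of an isomorphism class of non-zero left ideals
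$J \subset \Lambda$ is $1/[\operatorname{Aut}_{\Lambda}(J) : R^*] \leq 1$. By
Eichler's formula \cite[Theorem 26.1.5]{voight}, the total mass of all classes
is
\[ \frac{2 \zeta_F(2)}{(2\pi)^{2n}} \, p^{3(n-1)/2} \, h \, (p-1) \, , \]
where $\zeta_F$ is the Dedekind zeta function. The ideals fall into $h^+$
stable isomorphism classes \cite{swan}, and these all have the same mass
\cite[Section 5]{sv}. Thus the number of isomorphism classes of stably free
modules of rank one is at least
\begin{equation} \label{e.all}
(8\pi^2)^{-n} \, p^{3(n-1)/2} \, .
\end{equation}

Suppose one of these modules $M$ is not wide. Since $\tau^2$ acts as $-1$,
there exist $m \neq 0$ and $u \neq 0$ such that $|u(\gamma m)| \leq 3$ for
every $\gamma \in \Gamma$. The map
\[ M \longrightarrow I \, , \qquad
x \mapsto \sum_{\gamma \in \Gamma} u(\gamma^{-1} x) \, \gamma \]
is $\Gamma$-equivariant and non-zero. It is injective because
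$M \otimes \bbQ$ is a simple module. Thus $M$ is isomorphic to a submodule of
$I$ containing a non-zero element $z$ whose coefficients lie in $[-3, 3]$.
Since $\tau^2 z = -z$, there are at most $7^{2p}$ such elements $z$.

Give $\bbZ\Gamma = \bbZ^{4p}$ the standard Euclidean norm. The lattice
$\Lambda z$ has a basis consisting of $2p-2$ translates of $z$, each of length
$\leq \sqrt{36p}$, and the covolume of $I$ in its real span is $\geq 1$. By
Hadamard's inequality, $|I/\Lambda z| \leq (36p)^{p-1}$. By
Lemma~\ref{lem.submodules}, at most $(36p)^n$ submodules of $I$ contain $z$.
Hence the number of classes that are not wide is at most
\begin{equation} \label{e.bad}
7^{2p} (36p)^n = 49 \, (36 \cdot 7^4 \, p)^n \, .
\end{equation}
Since $8\pi^2 \cdot 36 \cdot 7^4 < 7 \cdot 10^6$ and $\sqrt{p} > 10^7$, the
ratio of \eqref{e.all} to \eqref{e.bad} is at least
$(10/7)^n/(49 p^{3/2}) > 1$.
\end{proof}

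\section{Torsors and their subfields}
\label{sect.torsors}

Let $M$ be a stably free $\Lambda$-module of rank one and let
$T = \Spec \bbC[M]$. We write $x^m$ for the monomial corresponding to
$m \in M$. Put
\[ A = \Hom(M/\fP M, \, \bbC^*) \, , \qquad G = A \rtimes \Gamma \, , \qquad
H = A \times \langle \sigma \rangle \, . \]
The group $G$ acts faithfully on $\bbC[M]$ by $\gamma(x^m) = x^{\gamma m}$ for
$\gamma \in \Gamma$ and $\psi(x^m) = \psi(m) x^m$ for $\psi \in A$.

As a module over the Dedekind ring $\bbZ[\zeta]$, the lattice $M$ is stably
free, and hence free of rank $2$. In particular, $A \simeq (\bbZ/p\bbZ)^2$.
The subgroups $\langle \sigma \rangle$ and $H \simeq (\bbZ/p\bbZ)^3$ are
normal in $G$, and $[G : H] = 4$.

Let $K$ be a field containing $\bbC$. By a \emph{$G$-extension} of $K$ we
shall mean a Galois field extension $L/K$, together with an identification
$\Gal(L/K) = G$. Given such an extension, we let $G$ act diagonally on $L[M]$
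and set
\[ E_L = \Spec L[M]^G \, , \qquad T_L = \Spec L^A[M]^{\Gamma} \, . \]
Then $T_L$ is a $K$-torus, which is stably rational by
Lemma~\ref{lem.stably-rational}, and $E_L$ is a $T_L$-torsor with function
field $L(M)^G$. The class of $E_L$ in $H^1(K, T_L)$ is killed by $p$, because
it is given by a cocycle with values in $A$.

\begin{defn} \label{def.brauer}
Let $K_1 = L^H$. By Kummer theory we can write $L^A = K_1(\sqrt[p]{a})$ and
$L^{\sigma} = K_1(\sqrt[p]{b_1}, \sqrt[p]{b_2})$. We define
$\cB(L) \subset \Br(K_1)$ as the subgroup generated by the symbol algebras
$(a, b_1)$ and $(a, b_2)$ of degree $p$. It does not depend on the choice of
$a$, $b_1$ and $b_2$.
\end{defn}

\begin{lem} \label{lem.sb}
Over $K_1$ the torsor $E_L$ is isomorphic to an open subset of a product
$P_1 \times P_2$ of Severi--Brauer varieties of dimension $p-1$, whose Brauer
classes generate $\cB(L)$.
\end{lem}

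\begin{proof}
As a $\langle \sigma \rangle$-lattice, $M$ is the sum of two copies of the
augmentation ideal of $\bbZ\langle \sigma \rangle$. This identifies $T$ with
the open torus in $\bbP^{p-1} \times \bbP^{p-1}$. Here $\sigma$ permutes the
coordinates of each factor cyclically, and the $i$th generator of $A$ acts by
$\operatorname{diag}(1, \zeta, \dots, \zeta^{p-1})$ on the $i$th factor and
trivially on the other one. The twist of the $i$th factor by $L/K_1$ is the
Severi--Brauer variety of $(a, b_i)$, for a suitable choice of Kummer
generators; see \cite[Sections 2.5 and 5.2]{gs}.
\end{proof}

\begin{prop} \label{prop.stable}
Let $L$ and $L'$ be $G$-extensions of $K$ such that $L^H = (L')^H$ and
$\cB(L) = \cB(L')$. Then $E_L$ and $E_{L'}$ are stably birational over $K$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem.sb}, the field $K_1(E_{L'})$ splits every element of
$\cB(L') = \cB(L)$, and therefore $E_L$ has a point over this field. Since
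$[K_1(E_{L'}) : K(E_{L'})] = 4$ and the class of $E_L$ is killed by $p$, the
torsor $E_L$ is already trivial over $K(E_{L'})$. Thus $E_L \times E_{L'}$ is
birational to $T_L \times E_{L'}$. By symmetry it is also birational to
$E_L \times T_{L'}$. Both tori are stably rational, and the proposition
follows.
\end{proof}

\subsection*{A congruence for degrees}

The next result is a variant of Rost's degree formula \cite{merkurjev}, in its
form for the Euler characteristic; cf.\ \cite{zainoulline} and \cite{haution}.
The $K$-theory of a product of Severi--Brauer varieties is used in a related
way by N.~Karpenko and A.~Merkurjev \cite{km-ed}.

\begin{prop} \label{prop.degree}
Assume that $|\cB(L)| = p^2$. Let $K \subset K' \subset K(E_L)$ be an
intermediate field such that $e = [K(E_L) : K']$ is finite and prime to $p$.
Then $e \equiv 1 \pmod p$. In particular, if $e < p$ then $K' = K(E_L)$.
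\end{prop}

\begin{proof}
Let $P = P_1 \times P_2$ be as in Lemma~\ref{lem.sb}, and let
$\alpha_1, \alpha_2 \in \Br(K_1)$ be the classes of the two factors. By
Quillen's theorem \cite[\S 8, Theorem 4.1]{quillen}, applied to each factor in
turn, the image of $K_0(P)$ in $K_0(\bbP^{p-1} \times \bbP^{p-1})$ under
extension of scalars is generated by the classes
\[ \ind(i \alpha_1 + i' \alpha_2) \, [\cO(-i, -i')] \, , \qquad
0 \leq i, i' \leq p-1 \, . \]
By our assumption the index is divisible by $p$ unless $i = i' = 0$.
Consequently,
\begin{equation} \label{e.chi-rank}
\chi(P, \xi) \equiv \rank(\xi) \pmod p \quad
\text{for every $\xi \in K_0(P)$.}
\end{equation}

Since $E_L$ is geometrically integral, $K' \otimes_K K_1$ is a subfield of
index $e$ in $K_1(P)$. Let $W$ be a smooth projective model of this field over
$K_1$. Choose a smooth projective variety $P'$, with a birational morphism
$\pi \colon P' \to P$, on which the map to $W$ becomes a morphism
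$f \colon P' \to W$. For any $\xi \in K_0(W)$ the projection formula and
\eqref{e.chi-rank} give
\[ \chi(W, \, \xi \cdot f_*[\cO_{P'}]) = \chi(P', f^* \xi) =
\chi(P, \pi_* f^* \xi) \equiv \rank(\xi) \pmod p \, , \]
where $f_*$ and $\pi_*$ are push-forwards in $K$-theory. The class
$f_*[\cO_{P'}]$ has rank $e$, and classes of rank $0$ are nilpotent. Hence
$f_*[\cO_{P'}]$ is invertible in $K_0(W)/pK_0(W)$. Taking $\xi$ to represent
its inverse, we see that $e \, \chi(W, \cO_W) \equiv 1 \pmod p$. Finally, $W$
is geometrically unirational and the characteristic is zero, so
$\chi(W, \cO_W) = 1$.
\end{proof}

\section{Newton polytopes and valuations}
\label{sect.newton}

In this section $M$ may be any lattice, and $d$ denotes its rank. The
\emph{terms} of a Laurent polynomial $f = \sum c_m x^m$ are the non-zero
summands $c_m x^m$. Its \emph{Newton polytope} is the convex hull of their
exponents. We refer to \cite{kollar-mori} for singularities of pairs and to
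\cite{lazarsfeld} for multiplier ideals.

\begin{lem} \label{lem.klt}
Let $k$ be a field of characteristic zero, $f \in k[M]$ be a non-zero Laurent
polynomial with Newton polytope $\Delta$, and $\lambda > 0$ be a rational
number such that
\begin{equation} \label{e.packing}
\lambda (\Delta - \Delta) \cap M = \{ 0 \} \, .
\end{equation}
Then the pair $(\Spec k[M], \, \lambda \dv f)$ is klt.
\end{lem}

\begin{proof}
The assertion is insensitive to extension of the base field, and $f$ is
defined over a finitely generated field. Thus we may assume $k = \bbC$. Choose
a smooth projective toric compactification $\overline{T}$ of
$T = \Spec \bbC[M]$ such that the support function of $\Delta$ is linear on
each cone of its fan. Let $P_{\Delta}$ be the nef toric divisor with polytope
$\Delta$, and let $P_Q$ be a very ample toric divisor, with polytope $Q$.

Let $N$ be a positive integer such that $N\lambda \in \bbZ$, and let $f_N$ be
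the pull-back of $f$ under the $N$th power map $T \to T$. The $\bbQ$-divisor
$\Xi = \lambda (\dv f_N + N P_{\Delta})$ on $\overline{T}$ is effective and
$\bbQ$-linearly equivalent to $N \lambda P_{\Delta}$. By Nadel vanishing and
Castelnuovo--Mumford regularity, the sheaf
\[ \cO \bigl( K_{\overline{T}} + N \lambda P_{\Delta} + (d+1) P_Q \bigr)
\otimes \cJ(\Xi) \]
is globally generated; see \cite[Proposition 9.4.26]{lazarsfeld}. We may take
$-K_{\overline{T}}$ to be the toric boundary, which is effective. Hence the
multiplier ideal $J = \cJ(T, \lambda \dv f_N) \subset \bbC[M]$ contains a
non-zero Laurent polynomial $g$ with exponents in $N \lambda \Delta + (d+1)Q$.

The ideal $J$ is invariant under translation by the $N$-torsion subgroup of
$T$. After replacing $g$ by one of its isotypic components, we may therefore
assume that its exponents are congruent modulo $NM$. If two of them differ by
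$Nm$, then
\[ m \in \lambda (\Delta - \Delta) + \frac{d+1}{N} \, (Q - Q) \, . \]
For large $N$ this forces $m = 0$, by \eqref{e.packing} and compactness. Then
$g$ is a monomial, so $J = \bbC[M]$ and $(T, \lambda \dv f_N)$ is klt. Since
the $N$th power map is \'etale and surjective, $(T, \lambda \dv f)$ is klt as
well.
\end{proof}

\subsection*{Relative log discrepancies}

Let $L$ be a finitely generated field over $\bbC$. A \emph{divisorial
valuation} of $L$ is a valuation $w = c \operatorname{ord}_S$, where $S$ is a
prime divisor on a smooth model of $L$ and $c > 0$ is rational. Its
restriction to a subfield containing $\bbC$ is divisorial or trivial, by
Abhyankar's inequality and \cite[Lemma 2.45]{kollar-mori}. For a non-zero
differential form $\eta$ of top degree on $L/\bbC$ we set
\[ \wt_w(\eta) = c \, (\operatorname{ord}_S(\eta) + 1) \, ; \]
cf.\ the weight function of \cite{mn}. If $w$ is trivial we set
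$\wt_w(\eta) = 0$. By the Riemann--Hurwitz formula, $\wt_w(\eta)$ does not
change when we extend $w$ and pull back $\eta$ to a finite extension of $L$.

If $w$ has a center on a smooth model $B$ of $L$ and $D$ is a divisor on $B$,
then $w(D)$ denotes the value of $w$ on a local equation of $D$ at this
center. The \emph{log discrepancy} of $w$ is
\[ \ld_B(w) = \wt_w(\eta) - w(\dv_B \eta) \, . \]
If $w$ is divisorial and $\bbZ$-valued, then $\ld_B(w)$ is a positive integer.
It equals $1$ only if $w$ is the order of vanishing along a prime divisor
of $B$.

Let $x_1, \dots, x_d$ be the monomials corresponding to a basis of $M$, and
let
\[ \omega = \frac{dx_1}{x_1} \wedge \dots \wedge \frac{dx_d}{x_d} \, . \]
For a divisorial valuation $v$ of $L(M)$, with restriction $w$ to $L$, we
define
\begin{equation} \label{e.rho}
\rho(v) = \wt_v(\omega \wedge \eta) - \wt_w(\eta) \, .
\end{equation}
This number is independent of $\eta$ and of the basis. It does not change if
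we replace $L$ by a finite extension, or multiply the $x_i$ by elements
of $L^*$.

\begin{prop} \label{prop.valuation}
Let $f = \sum c_m x^m \in L[M]$ be non-zero, and suppose that its Newton
polytope $\Delta$ and a rational number $\lambda > 0$
satisfy~\eqref{e.packing}. Then every divisorial valuation $v$ of $L(M)$
satisfies
\[ \lambda \bigl( v(f) - \min_m v(c_m x^m) \bigr) \leq \rho(v) \, . \]
In particular, $\rho(v) \geq 0$.
\end{prop}

\begin{proof}
Dividing $f$ by a term of minimal value, we may assume that
$\min_m v(c_m x^m) = 0$. Let $w = v|_L$, $u(m) = v(x^m)$ and
$T = \Spec \bbC[M]$. Below $B$ is a smooth model of $L$, on which $w$ has a
center, and which we are free to shrink around the generic point of this
center. We consider three cases.

\smallskip
Case 1: $w$ is trivial and $u = 0$. Then $v$ has a center on $B \times T$,
this center dominates $B$, and $\rho(v) = \ld_{B \times T}(v)$. The inequality
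follows from Lemma~\ref{lem.klt}, with $k = L$.

\smallskip
Case 2: $w$ is trivial and $u \neq 0$. Choose the basis of $M$ so that
$v(x_1) > 0$ and $v(x_i) = 0$ for $i \geq 2$. Let
$U = B \times \bbA^1 \times \bbG_m^{d-1}$ and $S = \{ x_1 = 0 \} \subset U$.
The center of $v$ on $U$ lies in $S$, and
\begin{equation} \label{e.rho-ld}
\rho(v) = \ld_U(v) - v(S) \, .
\end{equation}
After shrinking $B$, the function $f$ is regular on $U$. Its restriction to
$S$ is a non-zero Laurent polynomial whose Newton polytope lies in $\Delta$.
By Lemma~\ref{lem.klt}, after shrinking $B$ once more,
$(S, \lambda \dv f|_S)$ is klt. By inversion of adjunction
\cite[Theorem 5.50]{kollar-mori}, the pair $(U, S + \lambda \dv f)$ is plt,
and so log canonical, near $S$. Thus $\ld_U(v) \geq v(S) + \lambda v(f)$, as
desired.

\smallskip
Case 3: $w$ is non-trivial. After adjoining a root of a uniformizer to $L$, we
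may assume that $u(M) \subset w(L^*)$. Multiplying the $x_i$ by elements of
$L^*$, which does not affect the terms of $f$, we may then assume that
$u = 0$. Choose $B$ so that the center of $w$ is a smooth divisor $D$ and the
$c_m$ are regular on $B$. Let $U = B \times T$ and $S = D \times T$. Once
again the center of $v$ lies in $S$, formula \eqref{e.rho-ld} holds, and
$f|_S$ is a non-zero Laurent polynomial, now over $\bbC(D)$, whose Newton
polytope lies in $\Delta$. We conclude as in Case~2.
\end{proof}

\section{The genus of a fibering curve}
\label{sect.genus}

In this section we work in the following setting:
\[ \begin{array}{lcl}
M & & \text{a wide stably free $\Lambda$-module of rank one,} \\
B & & \text{a smooth projective complex variety, with $K = \bbC(B)$,} \\
L & & \text{a $G$-extension of $K$, with $G$ as in
Section~\ref{sect.torsors},} \\
D & & \text{a reduced divisor on $B$, along each component of which} \\
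  & & \text{the inertia group of $L/K$ is $\langle \sigma \rangle$,} \\
\mu & & \text{a positive integer bounding the multiplicity of $D$ at every
point.}
\end{array} \]
The last condition implies that $(B, \frac{1}{\mu} D)$ is log canonical
\cite[Proposition 9.5.13]{lazarsfeld}. In other words,
\begin{equation} \label{e.lc}
w(D) \leq \mu \ld_B(w)
\end{equation}
for every divisorial valuation $w$ of $K$.

Let $\bbC \subset k \subset K(E_L)$ be a subfield, algebraically closed in
$K(E_L)$, over which $K(E_L)$ has transcendence degree $1$. We do not assume
that $k$ contains $K$. Then $K(E_L) = k(C)$ for a smooth projective
geometrically connected curve $C$ over $k$. We identify the closed points of
$C$ with the corresponding valuations $v$ of $k(C)$, normalized to have value
group $\bbZ$. These valuations are divisorial over $\bbC$. For a
$\bbQ$-divisor $D'$ on $B$ we set
\[ D' \cdot C = \sum_{v \in C} \deg(v) \, v|_K(D') \, . \]
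This is the degree of the pull-back of $D'$ under the morphism of schemes
$C \to B$ induced by $K \subset k(C)$. It depends only on the $\bbQ$-linear
equivalence class of $D'$, and it is non-negative if $D'$ is effective or
ample.

\begin{thm} \label{thm.genus}
The genus of $C$ satisfies
\[ 2g(C) - 2 \geq \Bigl( K_B + \frac{1}{2\mu} D \Bigr) \cdot C \, . \]
\end{thm}

This may be viewed as an analogue of V.~G.~Sarkisov's theorem on conic bundles
with large discriminant \cite{sarkisov}, and the proof follows the pattern of
the Noether--Fano method \cite{im}.

\begin{proof}
For each $v \in C$ we write $w = v|_K$, and we fix an extension $\tilde{v}$ of
$v$ to $L(M)$. We abbreviate $\rho(\tilde{v})$ as $\rho(v)$.

Let $\eta$ be a non-zero rational form of top degree on $B$. The group
$\Gamma$ acts on $M$ with determinant $1$, since $\sigma$ has odd order and
$\tau^2 = -1$. Hence $\omega \wedge \eta$ is $G$-invariant, and so is a form of
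top degree on $k(C)/\bbC$. Dividing it by a form of top degree on $k/\bbC$, we
obtain a rational section of $\Omega^1_{C/k}$, whose order at $v$ is
$\wt_v(\omega \wedge \eta) - 1$. By \eqref{e.rho}, each $\rho(v)$ is an
integer, and
\begin{equation} \label{e.genus}
2g(C) - 2 = K_B \cdot C +
\sum_{v \in C} \deg(v) \bigl( \rho(v) + \ld_B(w) - 1 \bigr) \, .
\end{equation}

Next we construct a Laurent polynomial to which
Proposition~\ref{prop.valuation} can be applied. Since $k$ has greater
transcendence degree over $\bbC$ than $K$, there exists a
$\varphi \in k \setminus K$. Write $\varphi = f_1/f_2$, where $f_1$ and $f_2$
are relatively prime in the factorial ring $L[M]$. The $G$-invariant units of
$L[M]$ lie in $K$. Thus, after possibly inverting $\varphi$, we may assume
that $f_1$ is not a unit. Let
\[ f = \prod_{g \in G} g(f_1) \in L[M]^G \, . \]
The Newton polytope $\Delta$ of $f$ is $\Gamma$-invariant and is not a point.
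In particular, $\Delta = -\Delta$ and $\Delta - \Delta = 2\Delta$. Let
$\lambda > 0$ be the smallest real number such that $2\lambda\Delta$ contains
a non-zero point of $M$. Then $2\lambda\Delta$ contains the whole
$\Gamma$-orbit of this point. Since $M$ is wide,
\begin{equation} \label{e.width}
\lambda \min_{\Delta} u = - \lambda \max_{\Delta} u \leq -2 \quad
\text{for every non-zero $u \in \Hom(M, \bbZ)$.}
\end{equation}
Condition \eqref{e.packing} holds for every positive rational number smaller
than $\lambda$. By continuity, the inequality of
Proposition~\ref{prop.valuation} holds for $f$ and $\lambda$.

Choose a term $t$ of $f$ and let $h = \prod_{g \in G} g(t)$. Then $h$ is a
$G$-invariant unit of $L[M]$, so $h \in K^*$. Set
\[ \beta(v) = v(f) - \frac{v(h)}{|G|} \, . \]
Since $f$ and $h$ are rational functions on $C$, we have
$\sum_v \deg(v) \beta(v) = 0$. Since each $g(t)$ is a term of $f$,
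Proposition~\ref{prop.valuation} gives
\begin{equation} \label{e.beta}
\lambda \beta(v) \leq \rho(v) \, .
\end{equation}
In view of \eqref{e.genus}, it is now sufficient to prove that
\begin{equation} \label{e.local}
\rho(v) + \ld_B(w) - 1 \geq \frac{\lambda}{2} \beta(v) + \frac{1}{2\mu} w(D)
\end{equation}
for every $v \in C$. Let $u(m) = \tilde{v}(x^m)$. Note that if $w$ is trivial
then $\ld_B(w) = w(D) = 0$. Moreover, the residue field of $\tilde{v}$ then
contains $L$, so that $\tilde{v}$ is unramified over $v$ and is $\bbZ$-valued.

\smallskip
Case 1: $w$ is trivial and $u \neq 0$. Here $\beta(v) = v(f)$, and the minimal
value of a term of $f$ is $\min_{\Delta} u$. By
Proposition~\ref{prop.valuation} and \eqref{e.width},
$\lambda \beta(v) \leq \rho(v) - 2$. Hence
$\frac{\lambda}{2} \beta(v) \leq \frac{1}{2} \rho(v) - 1 \leq \rho(v) - 1$.

\smallskip
Case 2: $w$ is trivial and $u = 0$. Then $\rho(v)$ is the log discrepancy of
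$\tilde{v}$ on $\Spec L[M]$, a positive integer. If $\rho(v) \geq 2$ then
$\rho(v) - 1 \geq \frac{1}{2} \rho(v)$, and \eqref{e.local} follows from
\eqref{e.beta}. If $\rho(v) = 1$ then $\tilde{v}$ is the order of vanishing
along a prime divisor of $\Spec L[M]$. For every $g \in G$ we have
$\varphi = g(f_1)/g(f_2)$, in lowest terms, and $v(\varphi) = 0$ because
$\varphi \in k$. Thus $\tilde{v}(g(f_1)) = 0$ for every $g$. Consequently
$\beta(v) = 0$, and both sides of \eqref{e.local} vanish.

\smallskip
Case 3: $w$ is non-trivial and $\ld_B(w) \geq 2$. The left hand side of
\eqref{e.local} is at least $\frac{1}{2} \rho(v) + \frac{1}{2} \ld_B(w)$, and
we apply \eqref{e.beta} and \eqref{e.lc}.

\smallskip
Case 4: $w$ is the order of vanishing along a prime divisor of $B$. Here the
left hand side of \eqref{e.local} is $\rho(v)$. If $w(D) = 0$ then
\eqref{e.local} follows from \eqref{e.beta}. Otherwise $w(D) = 1$, and it is
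enough to show that the integer $\rho(v)$ is positive, since then
$\rho(v) \geq \frac{1}{2} \rho(v) + \frac{1}{2}$.

By our assumption on $D$, the valuation $\tilde{v}|_L$ has inertia group
$\langle \sigma \rangle$ and value group $\frac{1}{p} \bbZ$. Since $v$ has
value group $\bbZ$, the inertia group of $\tilde{v}$ over $v$ is non-trivial.
It is contained in the inertia group of $\tilde{v}|_L$, so it is equal to
$\langle \sigma \rangle$. In particular, $u$ is $\sigma$-invariant, and hence
$u = 0$. Choose a non-zero $m \in M$. Since $\sigma$ acts trivially on the
residue field of $\tilde{v}$, we have
\[ \tilde{v}(x^{\sigma m} - x^m) > 0 \, . \]
On the other hand, $\sigma m \neq m$, and both terms of this binomial have
value $0$. Applying Proposition~\ref{prop.valuation} to the binomial, with a
sufficiently small $\lambda$, we conclude that $\rho(v) > 0$.
\end{proof}

\section{Proof of Theorem~\ref{thm.main}}
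\label{sect.proof}

Let $Z$ and $p$ be as in Theorem~\ref{thm.main}. Fix a wide stably free
$\Lambda$-module $M$ of rank one, as in Proposition~\ref{prop.wide}, and let
$A \subset H \subset G$ be the associated groups. We shall first construct a
$G$-extension $L_0/K$ for which the stable birational type of $E_{L_0}$ is
easy to compute, and then modify it to obtain a highly ramified $G$-extension.

\subsection*{A generic extension}

The character group of $H$ is the direct sum of two non-isomorphic simple
$\bbF_p \langle \tau \rangle$-modules. The first is
$M/\fP M \simeq \bbF_{p^2}$, on which $\tau$ acts by a square root of $-1$.
The second is $\bbF_p$, on which $\tau$ acts by $-1$. Let $\theta$ be a
character of $H$ with non-zero components in both summands. Its four
$\tau$-conjugates are distinct, they generate the character group, and their
product is trivial.

Let $V$ be the $4$-dimensional representation of $G$ induced from $\theta$. An
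element of $G$ acting on $V$ by a scalar lies in $H$. This scalar is both a
$p$th and a $4$th root of unity, so the element is trivial. Thus $G$ acts
faithfully on $\bbP(V) = \bbP^3$. We let $G$ act trivially on $Z$ and set
\[ L_0 = \bbC(Z \times \bbP(V)) \, , \qquad K_1 = L_0^H \, , \qquad
K = L_0^G \, . \]

\begin{lem} \label{lem.generic}
(a) $|\cB(L_0)| = p^2$.

\smallskip
(b) The field $K(E_{L_0})$ is stably isomorphic to $\bbC(Z)$ over $\bbC$.
\end{lem}

\begin{proof}
(a) The group $H \simeq (\bbZ/p\bbZ)^3$ acts on $\bbP^3$ faithfully and
diagonally, so it is the full $p$-torsion subgroup of the diagonal torus.
Hence $K_1 = \bbC(Z)(t_1, t_2, t_3)$, where the $t_i$ are independent
variables, and $L_0$ is obtained by adjoining their $p$th roots. Taking
iterated residues, we see that the symbols $(t_1, t_2)$, $(t_1, t_3)$ and
$(t_2, t_3)$ are linearly independent over $\bbF_p$ in $\Br(K_1)$. In other
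words, the symbol map is injective on the exterior square of the subspace of
$K_1^*/K_1^{*p}$ spanned by $t_1, t_2, t_3$. The elements $a, b_1, b_2$ of
Definition~\ref{def.brauer} form a basis of this subspace, so $(a, b_1)$ and
$(a, b_2)$ are linearly independent.

\smallskip
(b) We have $K(E_{L_0}) = \bbC(Z \times \bbP(V) \times T)^G$. Since $G$ acts
faithfully on $T$, the no-name lemma (that is, Hilbert's Theorem~90 for
$\mathrm{GL}(V)$) shows that this field is purely transcendental over
$\bbC(Z \times T/G)$. It remains to show that $T/G$ is stably rational.

Note that $\bbC(T)^G = \bbC(M')^{\Gamma}$, where $M' = \fP M$. Multiplying the
isomorphism $M \oplus \Lambda^i \simeq \Lambda^{i+1}$ by $\fP$, and using
$\fP \simeq \Lambda$, we see that $M'$ is stably free of rank one. Let $U$ be
a faithful $2$-dimensional complex representation of $\Gamma$. The field
$\bbC(U)(M')^{\Gamma}$ is purely transcendental over $\bbC(M')^{\Gamma}$ by
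the no-name lemma, and it is stably rational over $\bbC(U)^{\Gamma}$ by
Lemma~\ref{lem.stably-rational}. Finally, $\bbC(U)^{\Gamma}$ is rational by
Castelnuovo's theorem.
\end{proof}

\subsection*{Adding ramification}

Let $B$ be a smooth projective model of $K$; its dimension is
$r = \dim(Z) + 3$. Let $\pi \colon \widetilde{B} \to B$ be the normalization
of $B$ in $L_0$. Fix a very ample divisor $\Theta$ on $B$ such that
$\pi^* \Theta$ is also very ample, and set $\mu = r \, |G| \, \Theta^r$.

\begin{prop} \label{prop.ramified}
For every $N \geq 1$ there exist a $G$-extension $L/K$ and a reduced divisor
$D$ on $B$ such that

\smallskip
(a) $D$ is linearly equivalent to $N |G| \Theta$ and has multiplicity
$\leq \mu$ at every point,

\smallskip
(b) $L^H = K_1$ and $\cB(L) = \cB(L_0)$, and

\smallskip
(c) the inertia group of $L/K$ along each component of $D$ is
$\langle \sigma \rangle$.
\end{prop}

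\begin{proof}
Let $S_0, \dots, S_N$ be general members of $|\pi^* \Theta|$. By Bertini's
theorem they are prime divisors. Since $|\pi^* \Theta|$ separates points, the
translates $g S_i$, for $g \in G$ and $0 \leq i \leq N$, are pairwise
distinct. Hence $L_0/K$ is unramified along $D_i = \pi(S_i)$, the $D_i$ are
distinct, and $D_i = \pi_* S_i$ is linearly equivalent to $|G| \Theta$. Let
$D = D_1 + \dots + D_N$.

If $Z' \subset B$ is an irreducible closed subvariety and $S_i$ contains no
component of $\pi^{-1}(Z')$, then $Z' \not\subset D_i$. Choosing the $S_i$ one
at a time, we may thus assume that no $r+1$ of the $D_i$ have a common point.
The multiplicity of $D_i$ at any point is at most its degree
$D_i \cdot \Theta^{r-1} = |G| \, \Theta^r$. This proves~(a).

We now construct $L$. Define $\epsilon \colon G \to \{ \pm 1 \}$ by
$g \sigma g^{-1} = \sigma^{\epsilon(g)}$; this character is trivial on $H$.
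Choose $\ell \in L_0$ with divisor $S_1 + \dots + S_N - N S_0$, and let
\[ y = \prod_{g \in G} g(\ell)^{\epsilon(g)} =
\mathrm{N}_{L_0/K_1} \Bigl( \, \prod_{i=0}^3 \tau^i(\ell)^{(-1)^i} \Bigr)
\in K_1 \, . \]
Then $g(y) = y^{\epsilon(g)}$ for every $g \in G$, and $y$ has a simple zero
along each of $S_1, \dots, S_N$. In particular, $y$ is not a $p$th power
in $L_0$.

Let $\widehat{L} = L_0(\nu)$, where $\nu^p = y$. Extend the action of $G$ to
$\widehat{L}$ by $g(\nu) = \nu^{\epsilon(g)}$, and let $\kappa$ be the
$L_0$-automorphism given by $\kappa(\nu) = \zeta \nu$. Then
$g \kappa g^{-1} = \kappa^{\epsilon(g)}$, and $\widehat{L}/K$ is Galois with
group $\langle \kappa \rangle \rtimes G$. The map
\[ \langle \kappa \rangle \rtimes G \longrightarrow G \, , \qquad
\kappa^i g \mapsto \sigma^i g \]
is a surjective homomorphism with kernel $\langle \kappa^{-1} \sigma \rangle$.
We define $L$ as the fixed field of this kernel. It is a $G$-extension of $K$,
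with $L^{\sigma} = L_0^{\sigma}$ and $L^H = K_1$.

Write $L_0^A = K_1(\alpha)$, where $\sigma(\alpha) = \zeta \alpha$ and
$\alpha^p = a \in K_1$. The element $\alpha\nu$ is fixed by
$\kappa^{-1} \sigma$ and by $A$, and is multiplied by $\zeta$ under $\sigma$.
Therefore
\[ L^A = K_1(\sqrt[p]{ay}) \, , \qquad
L^{\sigma} = L_0^{\sigma} = K_1(\sqrt[p]{b_1}, \sqrt[p]{b_2}) \, . \]
Since $y$ is a norm from $L_0$, it is a norm from each $K_1(\sqrt[p]{b_i})$.
Thus $(y, b_i)$ is split, and $(ay, b_i) = (a, b_i)$ in $\Br(K_1)$. This
proves~(b).

Finally, let $1 \leq i \leq N$. Since $L^{\sigma} \subset L_0$ is unramified
along $D_i$, the inertia groups of $L/K$ along $D_i$ lie in
$\langle \sigma \rangle$. At the place of $K_1$ lying under $S_i$, the element
$a = \alpha^p$ has order divisible by $p$, and $y$ has order $1$. Hence
$L^A/K_1$ is ramified at this place, and (c) follows.
\end{proof}

\subsection*{Conclusion of the proof}

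The number $\mu$ does not depend on $N$. We can therefore choose $N$, and then
$L$ and $D$ as in Proposition~\ref{prop.ramified}, so that
\begin{equation} \label{e.ample}
K_B + \frac{1}{2\mu} D - 2p \, \Theta \quad \text{is ample.}
\end{equation}
Let $X$ be a complex variety with function field $K(E_L)$. Its dimension is
$r + 2p - 2 = \dim(Z) + 2p + 1$.

\smallskip
(a) By Propositions~\ref{prop.ramified}(b) and~\ref{prop.stable}, $\bbC(X)$ is
stably isomorphic to $K(E_{L_0})$. By Lemma~\ref{lem.generic}(b), $X$ is
stably birational to $Z$.

\smallskip
(b) Assume, to the contrary, that there is a dominant rational map
$X \dashrightarrow Y \times \bbP^1$ of finite degree $< p$. Let $k$ be the
algebraic closure of $\bbC(Y)$ in $\bbC(X)$, let $C$ be the smooth projective
curve over $k$ with $k(C) = \bbC(X)$, and let $s$ be the coordinate on
$\bbP^1$. Then $\deg(s) = [k(C) : k(s)] < p$. By Theorem~\ref{thm.genus}
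and~\eqref{e.ample},
\begin{equation} \label{e.lower}
g(C) \geq 1 + p \, (\Theta \cdot C) \geq 1 \, .
\end{equation}

The compositum of $K$ and $k(s)$ is a subfield of index $< p$ in
$k(C) = K(E_L)$. By Lemma~\ref{lem.generic}(a) and
Proposition~\ref{prop.ramified}(b), $|\cB(L)| = p^2$. Thus
Proposition~\ref{prop.degree} tells us that this compositum is all of $k(C)$.

The field $K$ is generated over $\bbC$ by the ratios $\theta_i/\theta_0$,
where the $\theta_i$ form a basis of $H^0(B, \cO(\Theta))$. By the primitive
element theorem, a general $\bbC$-linear combination $t$ of these ratios
satisfies $k(C) = k(s, t)$. The function $t$ does not lie in $k$, because
$g(C) \neq 0$. Its polar divisor on $C$ is bounded by the pull-back of
$\{ \theta_0 = 0 \}$, so $\deg(t) \leq \Theta \cdot C$. Riemann's inequality
\cite[Corollary 3.11.4]{stichtenoth} now gives
\[ g(C) \leq (\deg(s) - 1)(\deg(t) - 1) \leq p \, (\Theta \cdot C) \, , \]
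contradicting \eqref{e.lower}. This completes the proof of
Theorem~\ref{thm.main}.
\qed

\begin{remark}
The assumption $p > 10^{14}$ is used only in the counting argument of
Proposition~\ref{prop.wide}, and we have not tried to optimize it. The theorem
holds for any prime $p \equiv 3 \pmod 4$ for which a wide stably free
$\Lambda$-module of rank one exists. Our argument does not exhibit such a
module explicitly, and it does not determine the exact value of $\irr(X)$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{bastianelli}
F. Bastianelli, \emph{On irrationality of surfaces in $\bbP^3$},
J. Algebra \textbf{488} (2017), 349--361.

\bibitem{bdelu}
F. Bastianelli, P. De Poi, L. Ein, R. Lazarsfeld, B. Ullery,
\emph{Measures of irrationality for hypersurfaces of large degree},
Compos. Math. \textbf{153} (2017), 2368--2393.

\bibitem{bcss}
A. Beauville, J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, P. Swinnerton-Dyer,
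\emph{Vari\'et\'es stablement rationnelles non rationnelles},
Ann. of Math. \textbf{121} (1985), 283--318.

\bibitem{cm}
N. Chen, O. Martin, \emph{A primer on measures of irrationality},
arXiv:2509.03783.

\bibitem{cs}
N. Chen, D. Stapleton, \emph{Fano hypersurfaces with arbitrarily large degrees
of irrationality}, Forum Math. Sigma \textbf{8} (2020), e24.

\bibitem{fiammengo}
E. Fiammengo, \emph{Hypersurfaces that are far from ruled}, arXiv:2611.22972.

\bibitem{gs}
P. Gille, T. Szamuely, \emph{Central Simple Algebras and Galois Cohomology},
Cambridge University Press, 2006.

\bibitem{haution}
O. Haution, \emph{Degree formula for the Euler characteristic},
Proc. Amer. Math. Soc. \textbf{141} (2013), 1863--1869.

\bibitem{hm}
W. Heinzer, T. T. Moh, \emph{On the L\"uroth semigroup and Weierstrass
canonical divisors}, J. Algebra \textbf{77} (1982), 62--73.

\bibitem{im}
V. A. Iskovskikh, Yu. I. Manin, \emph{Three-dimensional quartics and
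counterexamples to the L\"uroth problem}, Mat. Sb. \textbf{86} (1971),
140--166.

\bibitem{km-ed}
N. Karpenko, A. Merkurjev, \emph{Essential dimension of finite $p$-groups},
Invent. Math. \textbf{172} (2008), 491--508.

\bibitem{kollar-mori}
J. Koll\'ar, S. Mori, \emph{Birational Geometry of Algebraic Varieties},
Cambridge University Press, 1998.

\bibitem{lazarsfeld}
R. Lazarsfeld, \emph{Positivity in Algebraic Geometry II}, Springer, 2004.

\bibitem{merkurjev}
A. Merkurjev, \emph{Steenrod operations and degree formulas},
J. Reine Angew. Math. \textbf{565} (2003), 13--26.

\bibitem{mn}
M. Musta\c{t}\u{a}, J. Nicaise, \emph{Weight functions on non-Archimedean
analytic spaces and the Kontsevich--Soibelman skeleton},
Algebr. Geom. \textbf{2} (2015), 365--404.

\bibitem{quillen}
D. Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in Math.
\textbf{341}, Springer, 1973, 85--147.

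\bibitem{sarkisov}
V. G. Sarkisov, \emph{On conic bundle structures},
Izv. Akad. Nauk SSSR Ser. Mat. \textbf{46} (1982), 371--408.

\bibitem{sv}
D. Smertnig, J. Voight, \emph{Definite orders with locally free cancellation},
Trans. Amer. Math. Soc. Ser. B \textbf{6} (2019); arXiv:1903.10662.

\bibitem{stichtenoth}
H. Stichtenoth, \emph{Algebraic Function Fields and Codes}, second edition,
Springer, 2009.

\bibitem{swan}
R. G. Swan, \emph{Projective modules over group rings and maximal orders},
Ann. of Math. \textbf{76} (1962), 55--61.

\bibitem{totaro}
B. Totaro, \emph{Hypersurfaces that are not stably rational},
J. Amer. Math. Soc. \textbf{29} (2016), 883--891.

\bibitem{tz}
Yu. Tschinkel, Zh. Zhang, \emph{Universal torsors over quartic del Pezzo
surfaces and stable rationality}, arXiv:2608.20029.

\bibitem{vigneras}
M.-F. Vign\'eras, \emph{Simplification pour les ordres des corps de
quaternions totalement d\'efinis}, J. Reine Angew. Math. \textbf{286/287}
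(1976), 257--277.

\bibitem{voight}
J. Voight, \emph{Quaternion Algebras}, Graduate Texts in Math. \textbf{288},
Springer, 2021.

\bibitem{yang}
R. Yang, \emph{On irrationality of hypersurfaces in $\bbP^{n+1}$},
Proc. Amer. Math. Soc. \textbf{147} (2019), 971--976.

\bibitem{zainoulline}
K. Zainoulline, \emph{Degree formula for connective $K$-theory},
Invent. Math. \textbf{179} (2010), 507--522.

\end{thebibliography}

\end{document}
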